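\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\proba}{\mathbb P}
\newcommand{\B}{\mathbb B}
\newcommand{\tP}{\widetilde{\mathbb P}}
\newcommand{\tE}{\widetilde{\mathbb E}}
\newcommand{\T}{\mathcal T}
\newcommand{\F}{\mathcal F}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\up}{up}
\DeclareMathOperator{\down}{down}

\begin{document}
\title{Typical Distance, Radius, and Diameter\\ of Quadrangulations of Growing Genus.}
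\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider uniform bipartite quadrangulations with $n$ faces and genus $g$, where $g\to\infty$ and $g/n\to\theta\in[0,1/2)$. We prove that the typical distance, the radius seen from a typical vertex, and the diameter are equivalent to $L$, $2L$, and $3L$, with $L=(\log g)/c$. We identify the rate $c$, which is $(90g/n)^{1/4}$ when $g=o(n)$. We deduce that the Brownian surface of genus $g$ has diameter $(3+o(1))(80g)^{-1/4}\log g$. The proof rests on an exponential moment for labels on a tree whose leaves are glued.
\end{abstract}

\section{Introduction}
\subsection{Motivations and overview of the results}
We find the first order of the distances in a uniform quadrangulation whose genus diverges. The genus may grow at any speed, as long as its ratio to the number of faces stays away from the maximal value $1/2$. In this whole range the diameter is three times the typical distance.

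Distances in random maps are read on labelled trees. On the sphere, and for general face degrees, the labels become in the limit the Gaussian fields on looptrees of Blanc-Renaudie \cite{BR} and Marzouk \cite{Mar}, and the extrema of those fields give the size of the maps. Such labels are also the starting point for the Brownian sphere \cite{LG,Mie}, the stable carpets and gaskets \cite{CMR}, and the Brownian surfaces of fixed genus \cite{Cha,BM}. When the genus diverges the coding survives, but the labels obey about $2g$ constraints, and the law of the tree is biased by a factor exponential in $g$. Our purpose is to control the extrema in this situation.

When $g$ is proportional to $n$, Budzinski and Louf \cite{BL1,BL2} found the local limits. For triangulations, Budzinski, Chapuy, Louf \cite{BCL} then proved that the typical distance and the diameter are of order $\log n$. They conjectured that both are equivalent to constant multiples of $\log n$, with ratio $3$. We prove this statement for quadrangulations. Lions has worked on the typical distance in those triangulations (see \cite{Lio} for his local estimates), and we claim no priority for typical distances in linear genus. We know of no earlier result giving the constant for the diameter, or the distances when $1\ll g\ll n$, or the distances in Brownian surfaces of large genus. The pattern $1,2,3$ goes back to Janson's work on the weighted complete graph \cite{Jan}.

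\subsection{Labels on a glued tree: an overview}
By the bijections of Chapuy, Marcus, Schaeffer \cite{CMS} and of Chapuy, F\'eray, Fusy \cite{CFF}, the distances to a uniform vertex are the labels of a tree in which at most $3g$ leaves, the \emph{marks}, are glued in classes of equal label. The marks span a \emph{skeleton}, and the remaining subtrees carry free labels.

We show that the labels of the skeleton condense in a window of width $O(1/c)$. The expected number of subtrees which go at distance $r$ from this window is about $ge^{-cr}$. So the labels extend by $L=(\log g)/c$ on each side, which gives the typical distance $L$ and the radius $2L$. The diameter is reached between the tips of two such subtrees, whose bases are themselves at distance $L$.

\subsection{Local resampling and the soliton comparison}
The difficulty is to prove the condensation with the right exponent. Center the labels, and take $s$ slightly smaller than $c$. Let $M$ be the sum of $e^{s\ell}$ over the marks, and $S$ the same sum over all the nodes of the skeleton. We prove two inequalities which go in opposite directions.

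First, a class needs three leaves to reach the same label, so the marks avoid the sparse levels. By removing classes and inserting them back as in R\'emy's algorithm \cite{Rem}, we get $M\le\eta S+C_\eta g$ for any $\eta>0$. A folding argument excludes beforehand that the marks split into two distant groups.

Second, given the marks, the mean of $S$ is at most $CM$. Here we resample the labels in a bounded block, and compare them in the likelihood ratio order with an explicit fixed point. This fixed point is the soliton of Bouttier, Di Francesco, Guitter \cite{BDG}, with the sign of its parameter reversed. The two inequalities together force $M=O(g)$.

\paragraph{Plan of the paper:} Section \ref{Main} states the results, and derives the upper bounds from two estimates. Section \ref{Recall} gathers the known tools. Section \ref{Skeleton} describes the law of the skeleton. The two inequalities above are proved in Sections \ref{Marks} and \ref{Pinned}, which are independent of each other, and they are combined in Section \ref{ProfileSec}. Section \ref{Lower} contains the lower bounds. The volume of balls is treated in Appendix \ref{VolumeSec}.

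\section{Model and main results.}\label{Main}
\subsection{Quadrangulations, and the rate $c$}
All maps are drawn on closed orientable surfaces. Let $\mathcal Q(n,g)$ be the set of rooted bipartite quadrangulations with $n$ faces and genus $g$. They have $n+2-2g$ vertices. We fix a sequence of pairs $(n,g)$ such that
\[ g\to\infty\quad;\quad g/n\to\theta\in[0,1/2). \]
Let $Q$ be uniform in $\mathcal Q(n,g)$, let $d$ be its graph distance, and let $x,y$ be independent uniform vertices. For a vertex $a$ let $\rad(a):=\max_v d(a,v)$.

When $\theta>0$ we use the following case of Budzinski, Louf \cite[Theorem 1, Corollary 3]{BL2}. There is an injective function $\lambda:[0,1/2)\to(0,1/12]$ such that
\begin{equation}\label{Ratio} \frac{\#\mathcal Q(j-1,h)}{\#\mathcal Q(j,h)}\to\lambda(t)\qquad\text{whenever } j\to\infty,\ h/j\to t. \end{equation}
As \eqref{Ratio} holds along all sequences, $\lambda$ is continuous and the convergence is locally uniform in $t$. Tutte's formula gives $\lambda(0)=1/12$, so $\lambda$ is strictly decreasing. We define $c>0$ by
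\[ c:=(90g/n)^{1/4}\ \text{ if }\theta=0\quad;\quad \frac{\cosh c-1}{\cosh c+2}=\sqrt{1-12\lambda(\theta)}\ \text{ if }\theta>0, \]
and we let $L:=(\log g)/c$. In both cases $c$ is bounded and $c^4\asymp g/n$.

\subsection{The three distances}
\begin{theorem}\label{MainThm} We have the convergences in probability
\[ \frac{d(x,y)}{L}\to1\quad;\quad\frac{\rad(x)}{L}\to2\quad;\quad\frac{\diam(Q)}{L}\to3. \]
\end{theorem}
\begin{remarks} $\bullet$ When $g=o(n)$, the diameter is thus equivalent to $3(n/(90g))^{1/4}\log g$. This case does not use \eqref{Ratio}.\\
$\bullet$ We do not treat $\theta=1/2$, nor other face degrees.
\end{remarks}

For fixed $g$, Bettinelli and Miermont \cite[Theorem 1.1]{BM} prove that a uniform element of $\mathcal Q(n,g)$, with distances multiplied by $(9/(8n))^{1/4}$ and with the uniform measure on its vertices, converges in law for the Gromov--Hausdorff--Prokhorov topology. The limit $\mathbf S_g$ is the Brownian surface of genus $g$ and area $1$.

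\begin{corollary} Let $x,y$ be independent points of $\mathbf S_g$ sampled from its area measure. As $g\to\infty$, in probability,
\[ \frac{(80g)^{1/4}}{\log g}\big(d(x,y),\ \rad(x),\ \diam(\mathbf S_g)\big)\to(1,2,3). \]
\end{corollary}
\begin{proof} For fixed $g$, this triple is the limit in law of $(d(x,y),\rad(x),\diam(Q))\,(90g/n)^{1/4}/\log g$. Choose $n\ge g^2$ for which the two laws are at Prokhorov distance at most $1/g$, and apply Theorem \ref{MainThm} with $\theta=0$. \end{proof}

\subsection{The profile of distances, and the upper bounds}
From now on we fix $\e\in(0,1/4)$ and let
\[ s:=(1-\e)c\quad;\quad s':=(1-\e/2)c. \]
The letter $C$ denotes constants which depend only on $\theta$ and $\e$, and other dependencies are shown as subscripts. All estimates are meant for $n$ large enough. We write w.h.p. for ``with probability tending to $1$''. An event is \emph{exponentially unlikely} if its probability is at most $e^{-\gamma g}$, for some $\gamma>0$ which may depend on all the fixed parameters.

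For a vertex $a$ of $Q$ let
\[ \Phi(a):=\frac1{n^2}\sum_{u,v\ne a}e^{s(d(a,v)-d(a,u))}. \]
Our main estimate is the following.
\begin{theorem}\label{Profile} For every $t>0$, $\proba(\Phi(x)\ge t)\le C/t+Cg^{-3/2}$. \end{theorem}
\begin{remark} In particular, the distances between independent pairs of uniform vertices differ by $O(1/c)$ in probability. \end{remark}

\begin{proposition}\label{Volume} W.h.p. every ball of $Q$ of radius $r_0:=2/c+3$ has at least $ng^{-1-\e}$ vertices. \end{proposition}

Let us deduce the upper bounds. Each of those balls has at least two vertices, so it loses at most half of them when one vertex is removed. Take $u$ close to $a$, and $v$ close to a farthest vertex from $a$. We obtain that w.h.p., for every vertex $a$,
\[ \Phi(a)\ge\tfrac14g^{-2-2\e}e^{s(\rad(a)-2r_0)}. \]
By Theorem \ref{Profile}, w.h.p. $\Phi(x)\le g^\e$. Also the mean number of vertices $a$ with $\Phi(a)\ge g^{1+2\e}$ is at most $Cng^{-1-2\e}$. So w.h.p. every ball of radius $r_0$ contains a vertex $a$ with $\Phi(a)<g^{1+2\e}$. Since $\e$ is arbitrary and $r_0=o(L)$, w.h.p.
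\begin{equation}\label{Upper} \rad(x)\le(2+o(1))L\quad;\quad\diam(Q)\le(3+o(1))L. \end{equation}
The rest of Theorem \ref{MainThm} is proved in Section \ref{Lower}.

\section{Recalls from \cite{CMS,CFF,BDG}}\label{Recall}
\subsection{From quadrangulations to glued trees}
A \emph{labelling} of a connected graph is an integer function $\ell$ on its vertices, defined up to translation, which varies by at most $1$ along each edge. Let $U$ be a rooted labelled map with one face, $n$ edges, and genus $g$. Add a vertex $x$ inside the face. Join each corner to its \emph{successor}, that is the next corner along the face with a smaller label, or $x$ if there is none. By \cite{CMS}, the new edges form a bipartite quadrangulation $Q(U)$. Together with a choice of sign for the root, this is a bijection onto the pointed elements of $\mathcal Q(n,g)$. So we take $Q=Q(U)$ with $U$ uniform. For all vertices $v$ and corners $a,b$ of $U$,
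\begin{equation}\label{Labels} d(x,v)=\ell(v)-\min\ell+1\quad;\quad d(a,b)\le\ell(a)+\ell(b)-2\min_{[a,b]}\ell+2, \end{equation}
where $[a,b]$ is the set of corners from $a$ to $b$ along the face.

Consider now the plane trees with $n$ edges, equipped with a permutation of their vertices having $n+1-2g$ cycles, all of odd length. Merging each cycle into one vertex gives a graph. By \cite[Theorem 5]{CFF}, each graph is obtained in this way $4^g$ times as often as it is the graph of a rooted one-face map of genus $g$. The same then holds for labelled graphs.

We code a plane tree by a binary tree, by sending recursively the subtree of the first child to the left, and the rest to the right. The edges become the internal nodes, and the vertices become the leaves. A right child has the label of its parent, and a left child has an increment in $\{-1,0,1\}$.

A \emph{glued tree} of size $N$ is such a labelled binary tree with $N$ internal nodes, together with a label-preserving permutation of its leaves having $N+1-2g$ cycles, all odd. The \emph{marks} are the leaves which are not fixed, and the \emph{classes} are the cycles of marks. If there are $k$ marks and $q$ classes, then $k=2g+q\ge3q$, so
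\[ q\le g\quad;\quad 2g<k\le3g. \]
We also write $\proba$ for the uniform law on the glued trees of size $n$. Under $\proba$ the merged labelled graph is distributed as that of $U$.

\subsection{Boltzmann trees}
To the parameter $c$ we associate
\[ \xi:=e^{-c}\quad;\quad\rho:=\frac3{2+\cosh c}\quad;\quad z:=\frac{\rho(2-\rho)}{12}. \]
Then $1-\rho\asymp c^2$ and $1-12z=(1-\rho)^2$. In particular $z=\lambda(\theta)$ when $\theta>0$. Primes refer to the same quantities for another parameter $c'$.

A \emph{Boltzmann tree} is a labelled binary tree with root label $0$, sampled with weight $z$ per internal node. The total weight is $\rho/(6z)$. Each node is internal with probability $\rho/2$, and the left increments are uniform. The number of leaves has mean $\mu:=\frac{2-\rho}{2(1-\rho)}\asymp c^{-2}$, and second moment at most $Cc^{-6}$.

Let $p(K,m)$ be the probability that $K$ independent Boltzmann trees have $m$ leaves in total. For $1\le K\le m$, let $T:=2m-K$ and $\Delta:=K-(1-\rho)T=2(1-\rho)(K\mu-m)$. The cycle lemma gives $p(K,m)=\frac KT\binom Tm(1-\rho/2)^m(\rho/2)^{m-K}$. Hence, by Stirling's formula,
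\begin{equation}\label{Local} C^{-1}KT^{-3/2}e^{-C\Delta^2/T}\le p(K,m)\le CKT^{-3/2}e^{-\Delta^2/(CT)}. \end{equation}
Also the following ratio decreases with $K$:
\begin{equation}\label{Slope} \frac{p(K+1,m)}{p(K,m)}=\frac{K+1}{K}\,\frac{2(m-K)}{\rho(T-1)}=\frac{K+1}K\,\frac T{T-1}\Big(1-\frac{\Delta}{\rho T}\Big). \end{equation}

Let $X$ be the random walk with steps $-1,0,1$ of probabilities $1/6,2/3,1/6$. It describes the labels along a line of descent whose left and right steps are uniform. For $h\in\Z$,
\begin{equation}\label{Green} \sum_{j\ge0}\rho^j\,\proba(X_j=h)=\Gamma\xi^{|h|},\qquad\text{where }\ \Gamma:=\frac{\tanh(c/2)}{1-\rho}\asymp\frac1c. \end{equation}
Here $\xi$ is the generating function of the hitting time of $1$.

Finally by \cite{BDG}, for every integer $r\ge1$, a Boltzmann tree has a label at most $-r$ with probability
\begin{equation}\label{TwoPoint} \frac{(1-\xi)(1-\xi^2)\xi^r}{(1-\xi^{r+1})(1-\xi^{r+2})},\qquad\text{which is at most $Cc^2e^{-cr}$ if $r\ge1/c$.} \end{equation}

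\section{Basic properties of the skeleton}\label{Skeleton}
\subsection{The skeleton under the Boltzmann law}
Let $\B$ be the law on the glued trees of genus $g$ and of any size $N$, with weight $z^N$. So $\proba=\B(\cdot\,|N=n)$. We name the marks $1,\dots,k$ in a uniform order.

The \emph{skeleton} $\T$ is the binary tree whose leaves are the marks, and whose internal nodes are their $k-1$ branch points. It keeps the names, the permutation, and the labels of those $2k-1$ nodes. Each edge $e$ of $\T$ also keeps its \emph{offset} $o_e$, the label increment of the first step of the corresponding path. So $o_e\in\{-1,0,1\}$ for a left edge, and $o_e=0$ for a right edge. Writing $\Delta_e$ for the label increment along $e$, the \emph{energy} of $\T$ is
\[ H:=\sum_e|\Delta_e-o_e|. \]
When a translation has to be chosen, the mark $1$ has label $0$.

Let $K$ be the number of ancestors of marks which are not nodes of $\T$. They form $2k-1$ chains, one on each edge of $\T$ and one before its root. Each of them carries a subtree without marks, and summing over this subtree gives a step of $X$ with weight $\rho$. So by \eqref{Green}, $\B(\T)$ is proportional to
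\begin{equation}\label{Law} \frac{z^{k-1}\,\Gamma^{2k-2}}{k!\,(1-\rho)}\,\xi^H. \end{equation}
Given $\T$, the variable $K$ is distributed as a sum of independent variables
\begin{equation}\label{Chains} \sigma_0+\sum_{i=1}^{2k-2}\sigma_i+\sum_{i=1}^H\tau_i,\qquad\text{with }\ \E[(\rho'/\rho)^{\sigma_i}]=\Gamma'/\Gamma,\ \ \E[(\rho'/\rho)^{\tau_i}]=\xi'/\xi\ \text{ for } i\ge1, \end{equation}
and with $\sigma_0$ geometric. Given $(\T,K)$ the $K$ subtrees are independent Boltzmann trees. So, with $m:=n+1-k$, we have $\B(N=n|\T,K)=p(K,m)$.

\begin{lemma}\label{Size} For every $\delta>0$, the event $|N-n|>\delta n$ is exponentially unlikely under $\B$. \end{lemma}
\begin{proof} Assume first that $\theta=0$, so $c\to0$. For $c'\in[c/2,2c]$, let $Z(c')$ be the sum of \eqref{Law} over all skeletons, with parameter $c'$. Fix a shape and a permutation. The labels have $k+q-2$ degrees of freedom, and a comparison of the sum with an integral gives
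\[ \sum e^{-c'H}=e^{O(cg)}\,3^{k-1}\,(c')^{-(k+q-2)}\,I, \]
where $I$ is the integral of $\exp(-\sum_e|\Delta_e|)$ over real labels. We have $C^{-g}\le I\le C^g$. Indeed, restrict the labels to $[0,1]$ for the lower bound, and keep only a spanning tree of the merged skeleton for the upper bound. Moreover $12z'$, $c'\Gamma'/3$, and $6(1-\rho')/(c')^2$ are $e^{O(c)}$. Hence
\[ Z(c')=e^{O(cg)}\sum_{k\le3g}b_k\,(c')^{-(4k-2g-2)}, \]
with $b_k\ge0$ independent of $c'$. There are between $k!$ and $4^kk!$ named shapes. There are at most $k^{4g}/(2g)!\le C^gg^{2g}$ permutations with $k-2g$ cycles, and $(3g)!/(3^gg!)\ge C^{-g}g^{2g}$ allowed permutations when $k=3g$. So $b_k\le C^gb_{3g}$. Since $c\to0$, the terms with $k=3g-o(g)$ dominate, and
\[ \B[(z'/z)^N]=Z(c')/Z(c)=(c/c')^{10g}e^{o(g)}. \]
Take $(c')^4=(1-t)c^4$ with $|t|\le1/2$. The right hand side is $(1-t)^{-5g/2}e^{o(g)}$, and $\log(z'/z)\sim tc^4/36=5tg/(2n)$. Chernoff's bound with $t$ small, of either sign, concludes.

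Assume now that $\theta>0$. Then $\B(N=j)$ is proportional to $(j+2-2g)\,\#\mathcal Q(j,g)z^j$. Fix $\delta'>0$. By \eqref{Ratio}, uniformly for $j\ge(2+\delta')g$,
\[ \B(N=j)/\B(N=j-1)=\lambda(\theta)/\lambda(g/j)+o(1). \]
As $\lambda$ is strictly decreasing, the sizes $j\ge(2+\delta')g$ with $|j-n|>\delta n$ have total probability at most $e^{-\gamma g}$, with $\gamma>0$ independent of $\delta'$. The number of labelled one-face maps is nondecreasing in $j$, as one sees by adding a pendant edge at the root. So for $\delta,\delta'$ small the sizes $2g\le j<(2+\delta')g$ have probability at most $Cgz^{-\delta'g}e^{-\gamma g}$, which is exponentially small. \end{proof}

\subsection{Back to a fixed size}
Conditioning on $N=n$ may cost a factor $e^{o(g)}$, which is too much for polynomial estimates. So we compare $\proba$ to a law which is close to $\B$ under every local change.

\begin{lemma}\label{Transfer} The following assertions hold:
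\begin{itemize}
\item[(a)] $\B(N=n)\ge e^{-o(g)}/n$. Under $\proba$, w.h.p. $k+K\le Cnc^2$ and $k+K\le(1-1/C)n$.
\item[(b)] There is a law $\tP$ on skeletons with $\proba\le2\tP\le e^{o(g)}\B$. Given $k$ and the permutation, $\tP(\T)$ is proportional to a function $W_k(H)>0$, and uniformly in $k,H$,
\[ W_k(H+1)/W_k(H)=e^{-c(1+o(1))}. \]
\item[(c)] Let $i\le2$. Given $i$ distinct unmarked leaves $v_1,\dots,v_i$, let $\T^+$ be the skeleton spanned by them and the marks, and let $H^+$ be its energy. For every $F\ge0$,
\[ \E\Big[\sum_{v_1,\dots,v_i}F(\T^+)\Big]\le Cc^{-2i}\,\tE\Big[\sum_{\T^+}\frac{W_k(H^+)}{W_k(H)}F(\T^+)\Big], \]
where the last sum is over all the extensions of $\T$ by $i$ ordered unmarked leaves.
\end{itemize}
\end{lemma}
\begin{proof} Let $\mathcal A_\delta:=\{m\ge n/C_0,\ |K\mu-m|\le\delta n\}$. We first check that for $C_0$ large its complement is exponentially unlikely under $\B$. Given $(\T,K)$, the variable $N-n$ has mean $K\mu-m$ and variance at most $CK\mu n/g$. So if $|K\mu-m|>\delta n$, then $|N-n|>\delta n/2$ with conditional probability at least $1/2$, and Lemma \ref{Size} applies. The bound on $m$ is clear if $\theta=0$. If $\theta>0$, each $\sigma_i$ in \eqref{Chains} is positive with probability at least $1/C$, so $K<g/C$ is exponentially unlikely. Then use $m\ge K-(N-n)$ and Lemma \ref{Size}.

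By \eqref{Local}, for $\delta$ small, $p(K,m)\ge e^{-C\delta^2g}/n$ on $\mathcal A_\delta$. This gives $\B(N=n)\ge e^{-o(g)}/n$. Moreover we always have $p(K,m)\le Cg/n$. This is trivial if $\theta>0$. If $\theta=0$, it follows from \eqref{Local}, from $K\le(1-\rho)T+|\Delta|$, and from $T\ge m\sim n$. We may thus let $\delta\to0$ slowly enough, with $\delta\ge1/g$, so that
\begin{equation}\label{Negligible} (g/n)\,\B(\mathcal A_\delta^c)=o(\B(N=n)). \end{equation}
Then $\proba(\mathcal A_\delta)\to1$. As $\mu\asymp c^{-2}$ and $\mu\ge1+1/C$, (a) follows.

Toward (b), by \eqref{Slope} the function $\log p(\cdot,m)$ is concave, and on $\mathcal A_\delta$ its two slopes at $K$ are at most $C_1\delta c^2$ in absolute value. Let
\[ \tilde p(K,m):=\max_{j}\,p(j,m)\,e^{-C_1\delta c^2|K-j|}. \]
Then $p\le\tilde p\le Cg/n$, and $\tilde p=p$ on $\mathcal A_\delta$. Let $\tP$ be the law of $\T$ under $\B$ biased by $\tilde p(K,m)$. By \eqref{Negligible}, $\B[\tilde p]\sim\B[p]=\B(N=n)$, which gives the two dominations. We have $W_k(H)=\xi^H\B[\tilde p(K,m)|\T]$. Raising $H$ by one adds a variable $\tau_i$ to $K$, and by \eqref{Chains} $\E[e^{\pm C_1\delta c^2\tau_i}]=e^{O(\delta c)}$. Since $\log\tilde p(\cdot,m)$ is $C_1\delta c^2$-Lipschitz, (b) follows.

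Toward (c), decompose the tree along $\T^+$. Its weight is that of $\T$ times $(z\Gamma^2)^i\xi^{H^+-H}$. Its chains have a total length $K^+$, which is given by \eqref{Chains} with $H^+$ in place of $H$ and with $2i$ more variables $\sigma_j$. The size is then $n$ with probability $p(K^+,m-i)$. Adding $i$ trees reduced to a leaf shows that
\[ p(K^+,m-i)\le Cp(K^++i,m)\le C\tilde p(K^+,m). \]
Since $\E[e^{C_1\delta c^2\sigma_j}]\le2$, the mean of $\xi^{H^+}\tilde p(K^+,m)$ is at most $CW_k(H^+)$. Dividing by $\B(N=n)\sim\B[\tilde p]$ gives (c). \end{proof}

\subsection{Inserting a leaf}
For a node $w$ of a skeleton, let $I_w$ be the interval between its label and that of its parent. For the root let $I_w:=\{\ell(w)\}$. Let
\[ \Lambda(h):=\sum_we^{-s\dist(h,I_w)}\quad;\quad S^\pm:=\sum_we^{\pm s\ell(w)}\quad;\quad M^\pm:=\sum_{w\text{ mark}}e^{\pm s\ell(w)}. \]
When a leaf is removed, its parent disappears and two edges merge. The merged edge keeps the offset of the one closer to the root. This operation decreases $\Lambda$ and $S^\pm$. Also,
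\begin{equation}\label{Lambda} \Lambda(h)\le3e^{-sh}S^+\quad;\quad\sum_{h\in\Z}\Lambda(h)\le H+Cg/c. \end{equation}

Conversely, to insert a leaf of label $h$ we choose a node $w$, create a new node of label $h'$ just before $w$, and attach the leaf to it. There are six choices for the side and the new offset. The energy increases by some $\delta H$ with
\[ \dist(h',I_w)+|h-h'|-C\ \le\ \delta H\ \le\ 2|h'-\ell(w)|+|h-h'|+C. \]
The \emph{weight} of the insertion is $W(H+\delta H)/W(H)$, where $W$ is either $W_k$ or $H\mapsto\xi^H$. By Lemma \ref{Transfer} (b), this weight is at most
\begin{equation}\label{One} Ce^{-s'(\dist(h',I_w)+|h-h'|)}. \end{equation}
We sum over $h'$ and $w$, using $s'-s\asymp c$:
\begin{equation}\label{Insert} \text{the insertions of a leaf of label $h$ have total weight at most }\ C\Lambda(h)/c. \end{equation}

\section{Concentration of the marks}\label{Marks}
\subsection{Most marks lie in a single window}
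\begin{lemma}\label{Tight} For every $\eta>0$ there is $A$ such that, outside an event which is exponentially unlikely under $\tP$, some interval of length $A/c$ contains the labels of all but $\eta g$ marks. \end{lemma}
\begin{proof} By Lemma \ref{Transfer} (b) we may work under $\B$. We condition on $k$ and on the permutation, so a skeleton has weight $\xi^H$. The \emph{leader} of a class is its smallest name. At least two thirds of each class are not leaders.

\emph{Step 1: the energy.} Let $Z_0:=g^kc^{-(k+q-2)}$. As in the proof of Lemma \ref{Size}, the labels in $[0,\lceil1/c\rceil)$ give $\sum_\T\xi^H\ge C^{-g}Z_0$, and a spanning tree gives $\sum_\T\xi^{H/2}\le C^gZ_0$. So we may assume that $H\le Cg/c$.

\emph{Step 2: boundedly many windows.} Let $\beta>0$. The marks whose label satisfies $\Lambda\le\beta g$ form a union $J$ of classes. Fix $J$, and build the skeleton by inserting the marks $2,\dots,k$ in order. Recall that $\Lambda$ increases along the way. By \eqref{Insert} and \eqref{Lambda}, a leader, whose label is free, contributes at most $Cg/c^2$. Any other mark contributes at most $Cg/c$, and at most $C\beta g/c$ if it belongs to $J$. So the total weight is at most $C^gZ_0\beta^{2|J|/3}$. There are at most $2^g$ sets $J$. Thus for $\beta$ small, $|J|\ge\eta g/2$ is exponentially unlikely.

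Let $b:=\lceil1/c\rceil$, and call \emph{windows} the intervals $[ib,(i+1)b)$. Since $\log\Lambda$ is $s$-Lipschitz, by \eqref{Lambda} at most $C/\beta$ windows meet $\{\Lambda>\beta g\}$. Call a window \emph{heavy} if it contains at least $\alpha g$ marks. For $\alpha$ small, all but $\eta g$ marks lie in heavy windows.

\emph{Step 3: folding.} We now sum over the offsets. The weight of a skeleton becomes $\prod_eG_e(\Delta_e)$, where $G_e$ is, for a right and a left edge respectively,
\begin{equation}\label{Kernels} G_R(h):=\xi^{|h|}\quad;\quad G_L(h):=\xi^{|h-1|}+\xi^{|h|}+\xi^{|h+1|}. \end{equation}
Both functions are even and log-concave, and satisfy $\xi\le G(h+1)/G(h)\le1/\xi$.

Let $\mathcal E$ be the event that $\sum_e|\Delta_e|\le Cg/c$ and that two heavy windows have indices $i_1,i_2$ with $i_2-i_1\ge A$. It remains to prove that $\mathcal E$ is exponentially unlikely for $A$ large. Take $\T\in\mathcal E$, and let $t:=b\lfloor(i_2-i_1)/2\rfloor$. Let $h$ be a multiple of $b$ with $i_1b<h\le i_2b-t$. We color the nodes and change their labels as follows:
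\[ \ell<h:\text{ red, }\ell\mapsto\ell\quad;\quad h\le\ell<h+t:\text{ green, }\ell\mapsto2h-\ell\quad;\quad\ell\ge h+t:\text{ blue, }\ell\mapsto\ell-2t. \]
This change is $1$-Lipschitz, so the weight does not decrease. The two heavy windows, one red and one blue, become equal or adjacent. An edge $e$ crosses at most $|\Delta_e|/b+1$ multiples of $b$, and there are at least $A/2$ choices for $h$. So we can choose $h$ such that at most $Cg/A$ edges have ends of different colors.

\emph{Step 4: mixing.} In each of the two heavy windows, pick $j$ marks which are not leaders. Pair the two sets in increasing order of names, and exchange the names in each pair. Then give each of those leaves the folded label of its new class. This moves $2j$ labels by at most $2b$, so the resulting skeleton has weight at least $e^{-Cj}$ times that of $\T$.

From the result, the pair $(h,t)$, and the colors of the nodes, we can recover $\T$ and the picked marks. Indeed each class was monochromatic, so the picked names are those which now have a color different from their leader. We then undo the exchanges, restore the labels of the leaves, and unfold by using the colors. There are $O(g^2)$ pairs $(h,t)$. A given shape has at most $e^{\psi(A)g}$ colorings with at most $Cg/A$ bichromatic edges, where $\psi(A)\to0$ as $A\to\infty$. Therefore
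\[ \B(\mathcal E)\Big(\frac{2\alpha g}{3j}\Big)^{2j}e^{-Cj}\le Cg^2e^{\psi(A)g}. \]
Take $j=\lfloor\alpha g/C_2\rfloor$ with $C_2$ large, so that the left hand side is at least $\B(\mathcal E)e^j$. Then take $A$ large. \end{proof}

\subsection{The marks avoid the sparse levels}
Let $h_0$ be a median of the labels of the marks.
\begin{proposition}\label{First} For every $\eta>0$ there is $C_\eta$ such that, for both signs,
\[ \tP\big(M^\pm>\eta S^\pm+C_\eta\,g\,e^{\pm sh_0}\big)\le g^{-3/2}. \]
\end{proposition}
\begin{proof} By symmetry we treat the sign $+$, and we drop it from the notation. Let $A_1$ be given by Lemma \ref{Tight} with $\eta=1$. Let $\mathcal W$ be the event that some interval of length $A_1/c$ contains $g$ marks. Its complement is exponentially unlikely. For $1\le R\le g/2$, let $J_R$ be the set of marks with $e^{s\ell}\ge S/R$. It is a union of classes, and $|J_R|\le R$.

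Condition on $k$ and on the permutation. Let $J$ be a union of $q_J$ classes with $j\le R$ marks in total. We claim that
\begin{equation}\label{Sparse} \tP(\mathcal W,\ J_R=J)\le(CR/g)^j. \end{equation}
Condition also on the skeleton $\T'$ obtained by removing $J$. We may assume that $\T'$ has $g/2$ marks in an interval of length $A_1/c$. The skeleton $\T$ is obtained by inserting the marks of $J$ in order, and its conditional probability is proportional to the product of the weights of those insertions.

For a lower bound on the sum of those products, insert each mark just before one of the $g/2$ marks above, with $h,h'$ within $1/c$ of that interval. Each such insertion has weight at least $1/C$. So the sum is at least $(g/(Cc))^jc^{-q_J}$.

Now assume $J_R=J$. Let $S''\le S$ be the value of $S$ before the insertion of a mark of label $h$. Then $e^{sh}\ge S''/R$. By \eqref{Insert} and \eqref{Lambda}, the insertions of this mark have total weight at most $Cc^{-1}S''e^{-sh}\le CR/c$. For the first mark of a class we also sum over the allowed $h$, which costs a further factor $C/c$. So the event $J_R=J$ has weight at most $(CR/c)^jc^{-q_J}$. This proves \eqref{Sparse}.

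There are at most $\sum_{i\le j/3}\binom gi\le(3eg/j)^{j/3}$ sets $J$ of size $j$. So for $j\ge j_R:=R(R/g)^{1/10}$,
\[ \tP(\mathcal W,\ |J_R|=j)\le\Big(\frac{CR^3}{g^2j}\Big)^{j/3}\le\big(C(R/g)^{19/10}\big)^{j/3}. \]
Only $j\ge3$ can occur. Let $\delta>0$ be small and $R\le\delta g$. If $R\le g^{1/5}$, the sum over $j\ge\max(3,j_R)$ is $O(g^{-1.52})$. Otherwise $j_R\ge g^{0.12}$ and the sum is even smaller. Hence, with probability $1-o(g^{-3/2})$, we have $|J_R|\le j_R$ for all $R\ge1$ of the form $2^{-i}\delta g$. Grouping the marks according to $S/R\le e^{s\ell}<2S/R$, we then get
\[ \sum_{w\in J_{\delta g}}e^{s\ell(w)}\le\sum_Rj_R\,\frac{2S}R\le C\delta^{1/10}S. \]
Each other mark has $e^{s\ell}<S/(\delta g)$. By Lemma \ref{Tight}, we may assume that all but $\delta^2g$ marks lie in an interval of length $A/c$, and this interval contains $h_0$. So
\[ M\le(C\delta^{1/10}+\delta)S+3ge^Ae^{sh_0}. \]
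It remains to take $\delta$ small. \end{proof}

\section{Labels pinned at the leaves}\label{Pinned}
Let $\F$ be generated by the permutation, the named shape of $\T$, and the labels of the marks. In this section we prove:
\begin{proposition}\label{Second} We have $\tE[S^\pm|\F]\le CM^\pm$ and $\tE[S^+S^-|\F]\le CM^+M^-$. \end{proposition}

\subsection{The soliton}
For positive functions on $\Z$, write $f\preceq f'$ if $f/f'$ is nonincreasing. This is the likelihood ratio order. It is preserved by products, and by convolution with a log-concave function, and it implies the stochastic order for the normalized laws (see \cite{Kar}). Recall $G_R,G_L$ from \eqref{Kernels}. For $t>0$ and $h\in\Z$, write $u_h:=1+t\xi^h$, and let
\[ f^R_t(h):=\frac{\xi^h}{u_{h+1}u_{h+2}}\quad;\quad f^L_t(h):=\frac{\xi^h}{u_hu_{h+3}}\quad;\quad f_t:=f^L_tf^R_t. \]
Since $\xi$ is bounded away from $0$, we have uniformly in $t$ and $h$,
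\begin{equation}\label{Shape} f_t(h)\asymp t^{-2}\exp\big(-2|ch-\log t|\big). \end{equation}

\begin{lemma}\label{Soliton} The following assertions hold:
\begin{itemize}
\item[(a)] $G_R*f_t$ is a multiple of $f^R_t$, and $G_L*f_t$ is a multiple of $f^L_t$.
\item[(b)] There is $\vartheta\in[1/2,1)$, depending only on $\theta$, such that for all $t_1,t_2>0$ we have $f^L_{t_1}f^R_{t_2}\preceq f_t$ with $t:=\vartheta\max(t_1,t_2)+(1-\vartheta)\min(t_1,t_2)$.
\end{itemize}
\end{lemma}
\begin{proof} Toward (a), note that $t\xi(1-\xi)f^R_t(h)=1/u_{h+2}-1/u_{h+1}$. So by telescoping,
\begin{equation}\label{Telescope} f^R_t(h-1)+f^R_t(h)+f^R_t(h+1)=(\xi^{-1}+1+\xi)f^L_t(h). \end{equation}
Also $u_hu_{h+3}-u_{h+1}u_{h+2}=t\xi^h(1-\xi)(1-\xi^2)$, so $f^R_t-f^L_t$ is a positive multiple of $f_t$. By \eqref{Telescope}, so is $(\xi+\xi^{-1})f^R_t(h)-f^R_t(h-1)-f^R_t(h+1)$. Up to a constant, the inverse of this difference operator on bounded functions is the convolution with $G_R$. This proves the first claim, and the second follows from \eqref{Telescope}.

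Toward (b), let $\varphi(a):=\log\frac{1+a}{1+\xi a}$, whose derivative is $\frac{1-\xi}{(1+a)(1+\xi a)}$. Fix $h$. We have
\begin{align*} \phi_L(t)&:=\log\frac{f^L_t(h+1)}{\xi f^L_t(h)}=\varphi(t\xi^h)+\varphi(t\xi^{h+3}),\\ \phi_R(t)&:=\log\frac{f^R_t(h+1)}{\xi f^R_t(h)}=\varphi(t\xi^{h+1})+\varphi(t\xi^{h+2}). \end{align*}
Both functions are increasing and concave, and the ratio of their derivatives lies in $[\xi^6,\xi^{-6}]$. Choose $\vartheta$ with $\vartheta/(1-\vartheta)\ge\xi^{-6}$. By concavity,
\[ \phi_L(t_1)+\phi_R(t_2)-\phi_L(t)-\phi_R(t)\le\phi_L'(t)(t_1-t)+\phi_R'(t)(t_2-t)\le0.\qedhere \]
\end{proof}

\subsection{Resampling a block}
Let $V$ be a set of internal nodes of $\T$. We write $\B_V$ and $\tE_V$ for the expectations under $\B$ and $\tP$, given everything in $\T$ except the labels in $V$ and the offsets of the edges which touch $V$. For $u\in V$, let $\partial_u$ be the set of the first nodes outside $V$ on the lines of descent from $u$. For $v\in\partial_u$, let $|v|$ be the number of generations from $u$ to $v$.

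\begin{lemma}\label{Block} With a constant $C$ which does not depend on $V$, for every $u\in V$,
\[ \B_V\big[e^{s'\ell(u)}\big]^{s/s'}\le C\Big(\sum_{v\in\partial_u}e^{s\ell(v)}\Big)^{1-\e}\Big(\sum_{v\in\partial_u}\vartheta^{|v|}e^{s\ell(v)}\Big)^{\e}. \]
The same holds with $-\ell$ in place of $\ell$. \end{lemma}
\begin{proof} Write $a_v$ for the given labels on $\partial_u$, and $\Sigma:=\sum_ve^{sa_v}$. We may also condition on the label $a$ of the parent of $u$. The labels between $u$ and $\partial_u$ then have weight $G(\ell(u)-a)\prod_eG_e(\Delta_e)$, where the first factor is absent if $u$ is the root.

Define a law $\nu$ by two changes. We replace the first factor by $e^{c\ell(u)}$. We also free the label of each $v\in\partial_u$, and give it the weight $f_{t_v}$, where
\[ t_v:=C_3\Sigma\,e^{(c-s)a_v}. \]
Define $t_w$ recursively on the other nodes by the rule of Lemma \ref{Soliton} (b). Let $F_w(h)$ be the total weight of the subtree of $w$ when $\ell(w)=h$. If $w$ has children $w_1,w_2$, then $F_w=(G_L*F_{w_1})(G_R*F_{w_2})$. So by Lemma \ref{Soliton} and induction, $F_w\preceq f_{t_w}$. Since $F_u$ is also bounded, $e^{ch}F_u(h)$ is summable and $\nu$ is well defined. Under $\nu$, $\ell(u)$ is dominated by the law proportional to $e^{ch}f_{t_u}(h)$. Hence by \eqref{Shape},
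\[ \nu\big[e^{s'\ell(u)}\big]\le Ct_u^{s'/c}. \]

Under $\nu$, given all the other labels, the label of $v\in\partial_u$ dominates the law proportional to $e^{-ch}f_{t_v}(h)$. So by \eqref{Shape}, $\nu(\ell(v)<a_v)\le Ce^{ca_v}/t_v$. Those bounds sum to $C/C_3$. Thus for $C_3$ large, with probability at least $1/2$ we have $\ell(v)\ge a_v$ for all $v\in\partial_u$. Given such labels on $\partial_u$, the law of $\ell(u)$ under $\nu$ dominates its original law. Indeed $G(\cdot-a_v)$ increases with $a_v$ for $\preceq$, and the first factor has increased too. Therefore $\B_V[e^{s'\ell(u)}]\le2\nu[e^{s'\ell(u)}]$.

Finally $t_u=\sum_v\pi_vt_v$ for some weights $0\le\pi_v\le\vartheta^{|v|}$ of sum $1$. As $c-s\le s$, Jensen's inequality gives
\[ t_u\le C_3\Sigma\Big(\sum_v\pi_ve^{sa_v}\Big)^{(c-s)/s}. \]
We raise this to the power $s/c=1-\e$. The last assertion follows by symmetry. \end{proof}

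\begin{proof}[Proof of Proposition \ref{Second}] Fix an integer $D$, to be chosen later. For a node $u$, let $V_u$ be the set of the internal nodes which descend from $u$ in $0,\dots,D-1$ generations. Take two nodes $u,u'$ and let $V:=V_u\cup V_{u'}$.

We first compare $\tE_V$ and $\B_V$. Let $(\ell_*,o_*)$ be a choice of the free labels and offsets with minimal energy $H_*$. The map $(\ell,o)\mapsto(\lfloor(\ell+\ell_*)/2\rfloor,o_*)$ is at most $C_D$-to-one. By convexity, the image has energy at most $(H+H_*)/2+C_D$. Hence
\[ \B_V\big[e^{c(H-H_*)/2}\big]\le C_D. \]
By Lemma \ref{Transfer} (b), the density of $\tE_V$ with respect to $\B_V$ is proportional to a function whose logarithm is bounded in absolute value by $o(c)(H-H_*)$. So by Jensen's inequality each fixed moment of this density tends to $1$, uniformly. H\"older's inequality then gives, for $n$ large and every $Y\ge0$,
\begin{equation}\label{Holder} \tE_V[Y]\le2\,\B_V\big[Y^{s'/s}\big]^{s/s'}. \end{equation}

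Next, each node of $\partial_u$ has $|v|\le2D$, and is either a mark or has $|v|\ge D$. Define, with sums over the descendants of $u$, including $u$ itself,
\[ a_u^\pm:=\vartheta^{\e D}\sum_{D\le|v|\le2D}e^{\pm s\ell(v)}+\vartheta^{-D}\sum_{v\text{ mark},\,|v|\le2D}e^{\pm s\ell(v)}. \]
Since $Y_1^{1-\e}Y_2^\e\le\vartheta^{\e D}(Y_1+\vartheta^{-D}Y_2)$, the bound of Lemma \ref{Block} is at most $Ca_u^+$. If $u$ is a mark then trivially $e^{s\ell(u)}\le a_u^+$. Moreover $G_R,G_L$ are log-concave, so the labels satisfy the FKG inequality under $\B_V$ (see \cite{KR}), and
\[ \B_V\big[e^{s'\ell(u)-s'\ell(u')}\big]\le\B_V\big[e^{s'\ell(u)}\big]\,\B_V\big[e^{-s'\ell(u')}\big]. \]
With \eqref{Holder} we obtain, for a constant $C$ independent of $D$,
\[ \tE\big[e^{\pm s\ell(u)}\big|\F\big]\le C\,\tE[a_u^\pm|\F]\quad;\quad\tE\big[e^{s\ell(u)-s\ell(u')}\big|\F\big]\le C\,\tE[a_u^+a_{u'}^-|\F]. \]
We sum over $u,u'$, and use $\sum_ua_u^\pm\le(D+1)\vartheta^{\e D}S^\pm+C_DM^\pm$. For $D$ large this gives
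\begin{align*} \tE[S^\pm|\F]&\le\tfrac12\tE[S^\pm|\F]+CM^\pm,\\ \tE[S^+S^-|\F]&\le\tfrac12\tE[S^+S^-|\F]+C\,\tE[M^+S^-+S^+M^-|\F]. \end{align*}
All those expectations are finite. Indeed two labels differ by at most $H+k$, we have $W_k(H)\le W_k(0)e^{-s'H}$, and the number of skeletons of energy $H$ is polynomial in $H$. The proposition follows. \end{proof}

\section{Proof of Theorem \ref{Profile}}\label{ProfileSec}
By Proposition \ref{Second} and Markov's inequality, given $\F$ we have $S^+\le C_4M^+$ with probability at least $1/2$. Let $\eta:=1/(2C_4)$. If $S^+\le C_4M^+$ and $M^+>2C_\eta ge^{sh_0}$, then the event of Proposition \ref{First} occurs. As $M^+$ and $h_0$ are $\F$-measurable,
\[ \tP(M^+>2C_\eta ge^{sh_0})\le2g^{-3/2}, \]
and similarly for $M^-$. So the event $\mathcal G:=\{M^+M^-\le4C_\eta^2g^2\}\in\F$ satisfies
\begin{equation}\label{Good} \proba(\mathcal G^c)\le8g^{-3/2}\quad;\quad\tE[S^+S^-;\mathcal G]\le Cg^2. \end{equation}

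It remains to pass from the skeleton to all the leaves. We sum over all the insertions of one leaf, with $h$ free, each counted with its weight. By \eqref{One},
\[ \sum_{\text{insertions}}e^{\pm sh}\le Cc^{-2}S^\pm\quad;\quad\sum_{\text{insertions}}e^{s|h-h'|}\le Cc^{-2}\sum_w(1+c|I_w|)\le Cc^{-2}S^+S^-. \]
Insert a leaf $u$, and then a leaf $v$. The first insertion adds $e^{sh}+e^{sh'}$ to $S^+$. So the weighted sum of $e^{s(\ell(v)-\ell(u))}$ over both insertions is at most
\[ \sum_{\text{insertions}}e^{-sh}\,Cc^{-2}\big(S^++e^{sh}+e^{sh'}\big)\le Cc^{-4}S^+S^-. \]
If exactly one of $u,v$ is a mark, the corresponding sum is at most $Cc^{-2}S^+S^-$. If both are marks, it is at most $S^+S^-$. So by Lemma \ref{Transfer} (c) and \eqref{Good}, summing over all pairs of leaves of the glued tree,
\[ \E\Big[\sum_{u,v}e^{s(\ell(v)-\ell(u))};\mathcal G\Big]\le n+1+Cc^{-8}g^2\le Cn^2. \]
Each vertex of the merged graph comes from at least one leaf. We conclude by \eqref{Labels} and Markov's inequality. \qed

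\section{Lower bounds: end of the proof of Theorem \ref{MainThm}}\label{Lower}
\subsection{The branches of $U$}
We now work with the one-face map $U$. Its \emph{core} is obtained by erasing repeatedly the vertices of degree one. Let $\kappa$ be the number of edges of the core. In the glued tree those edges are ancestors of marks, so by Lemma \ref{Transfer} (a), w.h.p.
\begin{equation}\label{Core} \kappa\le Cnc^2\quad;\quad n-\kappa\ge n/C. \end{equation}
A \emph{branch} $B$ is an edge outside the core, incident to it at a vertex $b$ called the \emph{base}, together with the tree beyond that edge. Let $\up(B):=\max_B\ell-\ell(b)$ and $\down(B):=\ell(b)-\min_B\ell$. A \emph{Boltzmann branch} is an edge with a uniform increment, followed by a Boltzmann tree seen as a plane tree. It has $\mu$ edges on average.

We reroot $U$ at a uniform corner of its core. The \emph{frame} is the labelled core, with the number of branches in each of its corners. The places of the branches are called \emph{slots}, and $K^\circ$ is their number. Given the frame, the sequence of branches is uniform among those with $n-\kappa$ edges in total.

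\begin{lemma}\label{Frame} W.h.p. the frame has the following property. We have $K^\circ\asymp nc^2$, and there is $c'=(1+o(1))c$ such that the conditional law of the branches in any $\lfloor K^\circ/2\rfloor$ given slots is at most $C$ times the law of independent Boltzmann branches with parameter $c'$. \end{lemma}
\begin{proof} Let $\B$ also denote the law with weight $z^N$ on the rooted labelled one-face maps of genus $g$, where $N$ is the number of edges. The law of $N$ is the same as before. Under $\B$, given the frame, the branches are independent Boltzmann branches biased by $N$, because of the choice of the initial root. Before this bias, $N$ has mean $\bar N:=\kappa+K^\circ\mu$ and variance at most $C\bar Nn/g$. So if $|\bar N-n|>\delta n$, with $\delta<1$ fixed,
\[ \B\big(|N-n|\le\delta n/2\ \big|\text{ frame}\big)\le\frac{2n}{\bar N}\cdot\frac{C\bar Nn/g}{\delta^2n^2}\to0. \]
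By Lemma \ref{Size}, $|\bar N-n|>\delta n$ is thus exponentially unlikely under $\B$. Moreover if $n-\kappa\ge n/C$, then by \eqref{Local},
\[ \B(N=n|\text{ frame})=n\,p(K^\circ,n-\kappa)/\bar N\le C\sqrt g/n. \]
Hence by Lemma \ref{Transfer} (a) and \eqref{Core}, w.h.p. under $\proba$, $K^\circ\mu=(1+o(1))(n-\kappa)$. We then define $c'$ by $K^\circ\mu'=n-\kappa$.

We now use \eqref{Local} with parameter $c'$. The density to bound is $p(\lceil K^\circ/2\rceil,j)/p(K^\circ,n-\kappa)$, where $j$ is the number of edges left for the other slots. For the denominator $\Delta=0$, so it is at least $K^\circ n^{-3/2}/C$. The numerator is at most $CK^\circ n^{-3/2}$ if $j\ge n/C$. Otherwise it has $\Delta\ge K^\circ/4$, so it is at most $C(K^\circ)^{-2}$, which is smaller since $K^\circ\ge\sqrt n$. \end{proof}

Call a branch \emph{tall} if $\up(B)\ge(1-\e)L$ and $\down(B)\le\e L$, and \emph{flat} if $\up(B),\down(B)\le\e L$. Let $v_1,v_2$ be independent uniform vertices of $U$ outside the core.

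\begin{lemma}\label{Branches} W.h.p. the following assertions hold:
\begin{itemize}
\item[(a)] $v_1$ and $v_2$ lie in two distinct flat branches.
\item[(b)] Among the $\lfloor K^\circ/2\rfloor$ slots whose bases have the highest labels, at least two carry a tall branch.
\end{itemize}
\end{lemma}
\begin{proof} We condition on a frame as in Lemma \ref{Frame}, and use Boltzmann trees with parameter $c'$. The probability that $v_1,v_2$ are in the same branch is at most $CK^\circ c^{-6}/n^2\le C/g$. By \eqref{TwoPoint}, a Boltzmann branch fails to be flat with probability at most $Cc^2g^{-\e/2}$. So by the Cauchy--Schwarz inequality, the branch of $v_1$ fails to be flat with probability at most $CK^\circ(c^{-6}c^2g^{-\e/2})^{1/2}/n\le Cg^{-\e/4}$. This proves (a).

Toward (b), let $r:=\lceil(1-\e)L\rceil$. Let $Y$ be the number of leaves with label at least $r$ in a Boltzmann tree. By \eqref{Green}, a node of label $h$ has on average at most $Cc^{-2}\min(1,e^{-c'(r-h)})$ such descendants. Summing over the last common ancestor of two leaves,
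\[ \E[Y^2]\le\E[Y]+C\sum_hc^{-1}e^{-c'|h|}\,c^{-4}\min(1,e^{-2c'(r-h)})\le Cc^{-6}e^{-c'r}. \]
To bound from below $\E[Y;\min\ell\ge-\e L]$, we keep only the lines of descent which avoid $-r'$, where $r':=\lceil\e L/2\rceil$. By \eqref{TwoPoint}, each subtree along such a line stays above $-\e L$ with probability $1-o(c^2)$. So we may use \eqref{Green} with a parameter $c''=(1+o(1))c$. Among the walks from $0$ to a given $h\ge0$, those which visit $-r'$ have a proportion $e^{-2c''r'}\le1/2$ of the weight. Thus
\[ \E[Y;\min\ell\ge-\e L]\ge c^{-2}e^{-c''r}/C. \]
By the Cauchy--Schwarz inequality, a Boltzmann branch is tall with probability at least $c^2e^{-(2c''-c')r}/C=c^2g^{-1+\e+o(1)}$. Since $K^\circ\asymp g/c^2$, (b) follows from Lemma \ref{Frame}. \end{proof}

\subsection{The typical distance and the radius}
By Theorem \ref{Profile} and \eqref{Core}, w.h.p. the labels of $y,v_1,v_2$ are within $\e L$ of each other. So by Lemma \ref{Branches} (a), w.h.p. the bases of $v_1,v_2$ have labels within $3\e L$. Given the frame, and given that they are distinct, the slots of $v_1,v_2$ form a uniform pair. Hence the proportion of pairs of slots whose labels differ by more than $3\e L$ tends to $0$ in probability.

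Let $h_1$ be a median of the labels of the slots. It follows that w.h.p. the base of $v_1$ has its label within $3\e L$ of $h_1$, so $\ell(y)\le h_1+5\e L$. By Lemma \ref{Branches} (b), w.h.p. $\max\ell\ge h_1+(1-\e)L$. So, using also the symmetry $\ell\mapsto-\ell$, w.h.p.
\[ \max\ell-\ell(y)\ge(1-6\e)L\quad;\quad\ell(y)-\min\ell\ge(1-6\e)L. \]
By \eqref{Labels} and \eqref{Upper}, the sum of the two left hand sides is $\rad(x)-1\le(2+o(1))L$. Since $\e$ is arbitrary, $d(x,y)/L\to1$ and $\rad(x)/L\to2$ in probability.

\subsection{The diameter}
We need to know how the distances change when a branch is removed.
\begin{lemma}\label{Remove} Let $U'$ be obtained from a labelled one-face map $U$ by removing a branch $B$ with base $b$. Let $d,d'$ be the distances of $Q(U),Q(U')$. For all vertices $u,v$ of $U'$ and $w$ of $B$,
\[ d'(u,v)\le d(u,v)\le d'(u,v)+2\down(B)+2\quad;\quad d(w,v)\ge\ell(w)-\ell(b)+d'(b,v). \]
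\end{lemma}
\begin{proof} Let $\gamma_0$ be the corner of $U'$ which contained $B$, and let $\gamma_{-1},\gamma_{-2},\dots$ be its iterated successors, stopped at $x$. Attach to $Q(U')$ a new path $\gamma_1,\gamma_2,\dots$ at $b$. Map each vertex $w$ of $B$ to $\gamma_{\ell(w)-\ell(b)}$, and keep the other vertices of $Q(U)$, including $x$.

This map sends each edge to an edge or to a point. This is clear when the corner and its successor are both in $B$, or both outside $B$. If a corner of $B$ has its successor outside $B$, this successor is $x$ or the first corner after $\gamma_0$ with its label, so it is the next $\gamma_j$. Finally let $a$ be a corner outside $B$ whose successor is in $B\setminus\{b\}$. No corner between $a$ and $B$ has a label smaller than $\ell(a)$, so the successor of $a$ in $U'$ is $\gamma_{\ell(a)-1-\ell(b)}$. The two lower bounds on $d$ follow.

The only edges of $Q(U')$ missing from $Q(U)$ come from this last case. There $\ell(b)-\ell(a)+1\le\down(B)$, so by \eqref{Labels} both ends of such an edge are within $d$-distance $\down(B)+1$ of $b$. Given a $d'$-geodesic, we replace its part from the first to the last missing edge by a path through $b$. This gives the upper bound. \end{proof}

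Let $B_1',B_2'$ be the branches of $v_1,v_2$, and let $b_1,b_2$ be their bases. Let $B_1,B_2$ be two distinct tall branches chosen uniformly. By Lemma \ref{Branches}, w.h.p. those four branches exist and are distinct. In that case let $\widehat U$ be obtained from $U$ by exchanging $B_1$ with $B_1'$ and $B_2$ with $B_2'$, each branch keeping its labels relative to its base. Otherwise let $\widehat U:=U$.

Given the frame and the collection of branches, the assignment of the branches to the slots is uniform. The four branches are selected independently of this assignment. So $\widehat U$ has the law of $U$.

Removing the four branches from $U$ or from $\widehat U$ gives the same map. Let $d^\circ$ be the distance of its quadrangulation. We apply Lemma \ref{Remove} four times in $\widehat U$, to the highest vertices of $B_1$ and $B_2$. This gives
\[ \diam(Q(\widehat U))\ge2(1-\e)L+d^\circ(b_1,b_2). \]
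We apply it again four times in $U$, and use \eqref{Labels} inside the flat branches $B_1',B_2'$. We get w.h.p.
\[ d^\circ(b_1,b_2)\ge d(b_1,b_2)-8\e L-8\ge d(v_1,v_2)-14\e L-12. \]
By \eqref{Core} and the previous subsection, w.h.p. $d(v_1,v_2)\ge(1-\e)L$. So w.h.p. $\diam(Q)\ge(3-18\e)L$. With \eqref{Upper}, this ends the proof of Theorem \ref{MainThm}. \qed

\appendix
\section{Volume of balls: proof of Proposition \ref{Volume}}\label{VolumeSec}
We first adapt a reflection argument of Benjamini, H\"aggstr\"om, Mossel \cite{BHM}.
\begin{lemma}\label{Reflect} Let $\ell$ be a uniform labelling of a finite connected graph, and let $u,v$ be at distance $j$. Then $\E[\cosh(t(\ell(v)-\ell(u)))]\le e^{jt^2/2}$ for every $t>0$. \end{lemma}
\begin{proof} Let $u=u_0,\dots,u_j=v$ be a path, and set $\ell(u)=0$. Assume that $\ell(u_i)=h>0$ and $\ell(u_{i+1})=h+1$. The component of $u_{i+1}$ in $\{\ell\ne h\}$ lies above $h$, so it does not contain $u$. Reflecting this component about $h$ is an injection into the labellings with $\ell(u_i)=h$ and $\ell(u_{i+1})=h-1$. So, given $\ell(u_i)$, a step away from $0$ is at most as likely as a step toward $0$. Hence each step multiplies the mean of $\cosh(t\ell)$ by at most $\cosh t\le e^{t^2/2}$. \end{proof}

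\begin{proof}[Proof of Proposition \ref{Volume}] We may assume that $n>g^{1+\e}$, as otherwise there is nothing to prove. By \eqref{Core} we may condition on a value $\kappa\le C\sqrt{ng}=o(n)$. Follow the face of $U$ from its original root. Write $+1$ for each step along a branch away from the core, and $-1$ for every other step. Each word with $n-\kappa$ letters $+1$ and $n+\kappa$ letters $-1$ codes one cyclic arrangement of trees in the $2\kappa$ corners of the core, with a marked corner. So it comes from the same number of labelled maps, and the word is uniform. Its partial sums $(Y_i)$ have drift $-\kappa/n$.

The distance in $U$ between the corners $i<j$ is at most $Y_i+Y_j-2\min_{[i,j]}Y$. If $j-i\le n/g$, the drift over $[i,j]$ is at most $C\sqrt{j-i}$. By Hoeffding's inequality for sampling without replacement and dyadic chaining, this distance then has $p$-th moment at most $C_p(j-i)^{p/2}$. Given the unlabelled map, the labelling is uniform. So by Lemma \ref{Reflect}, the labels $\ell_i$ of the corners satisfy
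\[ \E\big[|\ell_j-\ell_i|^p\big]\le C_p(j-i)^{p/4}\qquad\text{for } j-i\le n/g. \]

Let $l:=\lceil ng^{-1-\e/2}\rceil\ge g^{\e/2}$, and cover the face by $O(g^{1+\e/2})$ intervals of $l$ steps. For $p>4$, by chaining again, the oscillation of $\ell$ on one interval exceeds $1/c$ with probability at most $C_p(lc^4)^{p/4}\le C_pg^{-\e p/8}$. So for $p$ large, w.h.p. all those oscillations are at most $1/c$. By \eqref{Labels} each interval then has diameter at most $2/c+2$ in $Q$.

By Hoeffding's inequality, w.h.p. each interval also contains at least $l/4\ge ng^{-1-\e}$ steps $+1$, and those steps lead to distinct vertices. Every vertex of $U$ belongs to an interval, and $x$ is adjacent to a vertex of $U$. The proposition follows. \end{proof}
\end{document}
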